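\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title{Holmgren's uniqueness theorem beyond quasianalytic classes}
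\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35A02; Secondary 26E10, 35B60, 35G10}
\keywords{Holmgren's theorem; Cauchy problem; unique continuation; ultradifferentiable functions}

\begin{document}
\begin{abstract}
Under a standard monotonicity condition on the weights, we determine the ultradifferentiable classes of coefficients for which Holmgren's uniqueness theorem holds. It holds for all linear equations and determined systems if and only if the class contains none of the Denjoy--Carleman classes given by $k!(\log k)^{\sigma k}$ with $\sigma>1$. In particular, it holds for some classes which admit partitions of unity.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical Background}
This paper deals with uniqueness in the non-characteristic Cauchy problem. Let $P=\sum_{|\alpha|\le r}a_\alpha(x)D^\alpha$, $D=-i\partial$, be an operator of order $r\ge1$ in an open set $\Omega\subseteq\R^{1+n}$. Its coefficients are smooth complex square matrices, and $p_r$ is its principal symbol. We say that $P$ has the \emph{uniqueness property} if the following is true for every $x_0\in\Omega$ and every real $C^1$ function $\varphi$ with $\det p_r(x_0,d\varphi(x_0))\ne0$: a distribution which solves $Pu=0$ near $x_0$ and vanishes where $\varphi<\varphi(x_0)$ vanishes near $x_0$. For a class $\U$ of smooth functions one may then ask:
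\begin{quote}
Does every operator with coefficients in $\U$, of any order and in any number of variables, have the uniqueness property?
\end{quote}
If so, we say that \emph{Holmgren's theorem holds for $\U$}.

For the analytic class this is the classical result of Holmgren \cite{Holmgren}, see also \cite[Theorem 8.6.5]{H1}. For smooth coefficients it is false, by examples of De Giorgi \cite{DG}, Cohen \cite{Cohen} and Pli\'s \cite{Plis}. Alinhac and Baouendi \cite{AB} showed that it fails even for the wave operator with a smooth potential. H\"ormander's refinement \cite{H2000} of their example shows in particular that it fails for every Gevrey class of order greater than one. We refer to \cite{FLL} for a recent discussion of how far analyticity can be relaxed in uniqueness theorems, and for positive results on Schr\"odinger operators.

For general operators, the best positive results known to us are those of F\"urd\"os \cite{F20} and F\"urd\"os--Nenning--Rainer--Schindl \cite{FNRS}. They prove Holmgren's theorem for quasianalytic classes, under regularity assumptions on the weights which include moderate growth. They use the fact that exterior normals of the support belong to the wavefront set of the class. This fails whenever the class contains test functions, so one might expect quasianalyticity to be the exact condition. We show that it is not, and we find the exact condition.

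\subsection{Statement of main results}
For a sequence $\bM=(M_k)_{k\ge0}$ of positive numbers we write $m_k=M_k/k!$. The Roumieu class $\E^{\{\bM\}}(\Omega)$ consists of the smooth functions $f$ such that for each $V\Subset\Omega$ there are $C,h>0$ with
\[
\sup_V|D^\alpha f|\le Ch^{|\alpha|}M_{|\alpha|}\qquad\text{for all }\alpha.
\]
For the Beurling class $\E^{(\bM)}(\Omega)$ such an estimate is required for every $h>0$. Square brackets stand for either case.

\begin{Def}
In this paper $\bM$ is called a \emph{weight sequence} if $M_0=1\le M_1$ and
\begin{equation}\label{root}
\sqrt[k]{m_k}\le\sqrt[k+1]{m_{k+1}},\qquad k\ge1.
\end{equation}
Its \emph{logarithmic index} is
\[
\iota(\bM)=\liminf_{k\to\infty}\frac{\log m_k}{k\log\log k}\in[0,\infty].
\]
\end{Def}

Condition \eqref{root} is one of those defining the weakly regular sequences of \cite{F22}. We need neither logarithmic convexity, nor derivation closedness, nor moderate growth.

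\begin{Ex}\label{examples}
For $\sigma\ge0$ the sequence $\bB^\sigma$, given by $B^\sigma_k=k!(\log(k+e))^{\sigma k}$, has index $\sigma$. By the Denjoy--Carleman theorem \cite[Sections 1.3 and 1.4]{H1}, the class $\E^{\{\bB^\sigma\}}$ contains cutoff functions exactly when $\sigma>1$. Hence every quasianalytic weight sequence has index at most $1$. The sequence
\begin{equation}\label{nqa}
M_k=k!\,\bigl(\log(k+e)\bigr)^{k}\bigl(\log\log(k+e^e)\bigr)^{2k}
\end{equation}
has index $1$ and is not quasianalytic.
\end{Ex}

For Denjoy--Carleman classes our answer is as follows.

\begin{Thm}\label{MainSeq}
For a weight sequence $\bM$ the following statements are equivalent:
\begin{enumerate}
\item Holmgren's theorem holds for $\E^{[\bM]}$.
\item Every scalar operator with coefficients in $\E^{[\bM]}$ has the uniqueness property.
\item $\iota(\bM)\le1$.
\end{enumerate}
\end{Thm}

\begin{Rem}
Theorem \ref{MainSeq} removes the moderate growth assumption from the quasianalytic case. More importantly, it covers classes such as \eqref{nqa}, in which coefficients can be cut off and glued. Nothing is assumed about the multiplicity of the characteristics or the convexity of the surface.
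\end{Rem}

There is a similar statement for the classes of Braun--Meise--Taylor \cite{BMT}. A \emph{weight function} is a continuous increasing function $\omega$ on $[0,\infty)$, vanishing on $[0,1]$, such that $\omega(2t)=O(\omega(t))$, $\log t=o(\omega(t))$, and $\omega\circ\exp$ is convex. We put
\[
W^h_k=\sup_{t\ge1}t^ke^{-\omega(t)/h}.
\]
The classes $\E^{\{\omega\}}$ and $\E^{(\omega)}$ are defined by local estimates $|D^\alpha f|\le CW^h_{|\alpha|}$, for some $h>0$ and for all $h>0$, respectively.

\begin{Thm}\label{MainOmega}
Let $\omega$ be a weight function which is concave for large $t$. Then Holmgren's theorem holds for $\E^{[\omega]}$ if and only if there is no $\sigma>1$ with $\omega(t)=O\bigl(t/(\log t)^\sigma\bigr)$.
\end{Thm}

Our starting point is the idea by which F\"urd\"os \cite{F22} removed moderate growth from the Kotake--Narasimhan theorem. By \eqref{root}, the first $N$ derivatives of a function of class $\bM$ obey analytic estimates with radius of order $m_N^{-1/N}$. With $\Theta_N=N\sqrt[N]{m_N}$ this reads
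\begin{equation}\label{key}
\binom Nk M_k\,\Theta_N^{-k}\le1,\qquad 0\le k\le N.
\end{equation}
In \cite{F22} this inequality controls the commutators in an argument with nested neighborhoods. We use the same idea to conjugate the coefficients by Fourier multipliers of order $-2N$, and we then propagate smallness of low frequencies through nested half-spaces. Propagation of this kind was used by Laurent and L\'eautaud \cite{LL} for partially analytic coefficients, building on Tataru \cite{Tataru}.

Each step divides $N$ by a constant, so there are about $\log N$ steps. If a step advances only by the radius $\eps\approx m_N^{-1/N}$, one cannot get past quasianalytic classes. The main new point is that a step can advance by $\eps^{1-\gamma}$ for some $\gamma>0$. This comes from the convexity of the logarithm of a weighted norm as a function of the weight. The use of a whole family of exponential weights, and of the concentration which most of them produce, goes back to Wolff \cite{Wolff}. Our counterexamples follow the scheme of Cohen and Pli\'s, in which solutions of increasing frequency dominate in turn. We glue these solutions by holomorphic cutoffs in a cusp.

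Section \ref{Structures} collects the facts on weights that we need and states Theorem \ref{Main}, which implies both theorems above. Section \ref{Estimate} contains the propagation estimate. Theorem \ref{Main} is proved in Section \ref{Proof}, and Section \ref{Remarks} adds some remarks.

\section{Ultradifferentiable structures}\label{Structures}
\subsection{Weight sequences}
\begin{Lem}\label{stability}
Let $\bM$ be a weight sequence.
\begin{enumerate}
\item $\E^{\{\bM\}}$ is an algebra, and it is stable under composition with real analytic maps on either side.
\item If $0\le\sigma<\iota(\bM)$, then $\E^{\{\bB^\sigma\}}\subseteq\E^{(\bM)}$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{root}, the sequence $m_k$ is increasing and $m_{k_1}\cdots m_{k_j}\le m_{k_1+\dots+k_j}$. So (1) follows from the formulas of Leibniz and Fa\`a di Bruno. In case (2) we have $(B^\sigma_k/M_k)^{1/k}\to0$.
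\end{proof}

We write points of $\R^{1+n}$ as $(s,y)$, and $\hat a(s,\zeta)$ is the Fourier transform in $y$. The next lemma is our version of \eqref{key}.

\begin{Lem}\label{frozen}
Let $\bM$ be a weight sequence and $\sigma>\iota(\bM)$. There is an infinite set $\mathcal N\subseteq\N$ with the following property. Let $a$ be of class $\{\bM\}$ near $[-T,T]\times\R^n$ and vanish for large $|y|$. Then there is $C_0$ such that for all large $N_*\in\mathcal N$, with $\eps=(\log N_*)^{-\sigma}$,
\[
\sum_{1\le k\le 3N_*/4}\frac{(6\eps)^k}{k!}\int|\zeta|^k|\hat a(s,\zeta)|\,d\zeta\le C_0\eps,\qquad |s|\le T.
\]
\end{Lem}
\begin{proof}
Choose $\iota(\bM)<\sigma_1<\sigma$, and let $\mathcal N$ consist of the $N_*$ with $m_{N_*}^{1/N_*}\le(\log N_*)^{\sigma_1}$. Integration by parts bounds the $k$-th term by $C^{k+1}\eps^km_{k+n+1}$. By \eqref{root},
\[
m_{k+n+1}\le(\log N_*)^{\sigma_1(k+n+1)}\qquad\text{if }k+n+1\le N_*.
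\]
Hence there is $k_0$, independent of $N_*$, such that for $k\ge k_0$ the $k$-th term is at most
\[
\eps\, C^{k+1}(\log N_*)^{-(\sigma-\sigma_1)k/2}.
\]
These bounds add up to $O(\eps)$, and each term with $k<k_0$ is $O(\eps)$.
\end{proof}

\subsection{Weight functions and weight matrices}
\begin{Lem}\label{omega}
Let $\omega$ be a weight function which is concave on $[t_0,\infty)$.
\begin{enumerate}
\item If $\omega(t)=O(t/(\log t)^\sigma)$ for some $\sigma>1$, then $\E^{\{\bB^{\sigma'}\}}\subseteq\E^{(\omega)}$ for $1<\sigma'<\sigma$.
\item Otherwise there is, for every $h>0$, a weight sequence $\bM$ with $W^h_k\le M_k$ and $\iota(\bM)\le1$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) For $t=k(\log k)^\sigma$ we have $\omega(t)\le Ck$. Hence $W_k^h\ge(e^{-C/h}k(\log k)^\sigma)^k$ for large $k$.

(2) Define $\bM$ by $M_0=1$ and $m_k^{1/k}=\max_{1\le j\le k}(W_j^h/j!)^{1/j}$. Given $\sigma>1$, there are arbitrarily large $T$ with $\omega(T)\ge T(\log T)^{-\sigma}$. For $t\le T$ concavity gives $\omega(t)\ge t(\log T)^{-\sigma}-t_0$, and so
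\[
t^je^{-\omega(t)/h}\le e^{t_0/h}j!\,\bigl(h(\log T)^\sigma\bigr)^j.
\]
For $t\ge T$ the convexity of $\omega\circ\exp$ gives $\omega(t)\ge\omega(T)\log t/\log T$. Thus $t^je^{-\omega(t)/h}\le1$ if $j\le\sqrt T$ and $T$ is large. It follows that $m_N^{1/N}\le C(\log N)^\sigma$ for $N=\lfloor\sqrt T\rfloor$, so $\iota(\bM)\le\sigma$.
\end{proof}

In analogy with \cite{RS}, a \emph{weight matrix} $\fM$ is a pointwise totally ordered family of weight sequences. A function is of class $\{\fM\}$ if near each point it is of class $\{\bM\}$ for some $\bM\in\fM$. It is of class $(\fM)$ if it is of class $(\bM)$ for all $\bM\in\fM$. We set
\[
\iota\{\fM\}=\sup_{\bM\in\fM}\iota(\bM),\qquad \iota(\fM)=\inf_{\bM\in\fM}\iota(\bM).
\]

\subsection{The main theorem}
\begin{Thm}\label{Main}
\leavevmode
\begin{enumerate}
\item For all positive integers $n,r,d_0$ there is $\gamma>0$ with the following property. If $\bM$ is a weight sequence with $\iota(\bM)\le1+\gamma$, then every $d_0\times d_0$ system of order $r$ in $1+n$ variables with coefficients in $\E^{\{\bM\}}$ has the uniqueness property.
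\item Let $r\ge2$ and $\sigma=1+5/(r-1)$. Near the origin of $\R^{1+5}$ there are a scalar operator $P$ of order $r$ with coefficients in $\E^{\{\bB^\sigma\}}$ and a function $u\in\E^{\{\bB^\sigma\}}$ such that $\{s=0\}$ is non-characteristic, $Pu=0$ and $\supp u=\{s\ge0\}$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{matrix}
Holmgren's theorem holds for $\E^{[\fM]}$ if $\iota[\fM]\le1$. Otherwise it fails already for scalar operators.
\end{Cor}
\begin{proof}
Let $\iota[\fM]\le1$, let $P$ be given, and let $\gamma$ be the corresponding constant. Near any point the coefficients lie in $\E^{\{\bM\}}$ for some $\bM\in\fM$ with $\iota(\bM)\le1+\gamma$, so Theorem \ref{Main}(1) applies. If $\iota[\fM]>1$, then $\E^{[\fM]}$ contains $\E^{\{\bB^\sigma\}}$ for some $\sigma>1$ by Lemma \ref{stability}(2). We then use Theorem \ref{Main}(2) with $r$ large.
\end{proof}

Theorem \ref{MainSeq} is the case $\fM=\{\bM\}$. Theorem \ref{MainOmega} follows in the same way from Theorem \ref{Main} and Lemma \ref{omega}.

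\section{The fundamental estimate}\label{Estimate}
In this section we consider a first order system
\begin{equation}\label{system}
\partial_su=\sum_{j=1}^nA_j(s,y)\partial_{y_j}u+A_0(s,y)u\qquad\text{in }(-T,T)\times\R^n.
\end{equation}
The $A_j$ are smooth $d\times d$ matrices on $[-T,T]\times\R^n$ which vanish for large $|y|$. We fix a solution such that, for some $\mu\in\N$,
\begin{equation}\label{solution}
u\in L^2\bigl((-T,T);H^{-\mu}(\R^n)\bigr),\qquad\supp u\subseteq\{s\ge0,\ |y|\le1\}.
\end{equation}
Here $D=D_y$, and $\|\cdot\|$ is the $L^2$ norm. We measure the low frequencies of $u$ by
\[
\LL(\lambda,s_0)=\|1_{|D|\le\lambda}u\|_{L^2(s<s_0)}.
\]
We also fix a constant $C_0$. A pair $(N,\eps)\in\N\times(0,1)$ is called \emph{admissible} if $\eps\ge1/N$ and
\begin{equation}\label{admissible}
\sum_{k=1}^{3N}\frac{(6\eps)^k}{k!}\int|\zeta|^k|\hat A_j(s,\zeta)|\,d\zeta\le C_0\eps,\qquad |s|\le T,\quad 0\le j\le n.
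\end{equation}
For such a pair we put $\lambda=N/\eps$, so that $N\le\lambda\le N^2$.

For $\xi,\eta\in\R^n$ with $|\eta|\le1$ we define
\[
\kappa(\xi)=\frac{\xi}{1+\xi\cdot\xi},\qquad E_\eta(\xi)=(1+\xi\cdot\xi)^{-N}e^{N\eta\cdot\kappa(\xi)}.
\]
The map $\kappa$ is $1$-Lipschitz and $|\kappa|\le1/2$. Moreover, $|\nabla E_\eta|\le2NE_\eta$.

\begin{Lem}\label{conjugation}
If $(N,\eps)$ is admissible, then $E_\eta(D/\lambda)A_j=(A_j+R_j)E_\eta(D/\lambda)$ on $H^{-2N}(\R^n)$, where $R_j=R_j(s)$ has norm at most $C_0\eps$ on $L^2(\R^n)$.
\end{Lem}
\begin{proof}
We have
\[
\Bigl|\log\frac{E_\eta(\xi)}{E_\eta(\xi')}\Bigr|\le2N\log(1+|\xi-\xi'|)+N\min(|\xi-\xi'|,1)\le3N\log(1+2|\xi-\xi'|).
\]
On the Fourier side, the kernel of $R_j$ is therefore dominated by the convolution kernel
\[
\bigl((1+2|\zeta|/\lambda)^{3N}-1\bigr)|\hat A_j(s,\zeta)|.
\]
Since $\binom{3N}k(2/\lambda)^k\le(6\eps)^k/k!$, its $L^1$ norm is at most $C_0\eps$.
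\end{proof}

The gain over the analytic radius comes from the next lemma. It says that a relation between $\tau$ and $\nabla_\eta\Psi$, for a convex function $\Psi(\tau,\eta)$, may be differentiated in $\tau$ with $\nabla_\eta\Psi$ held fixed.

\begin{Lem}\label{convex}
Let $U'\Subset U\subseteq(-1,1)\times\R^n$ be bounded convex open sets, let $R\ge1$, and put $c_n=1/(12n+12)$. There are $C,\delta_0>0$ with the following property.

Let $\Psi(\tau,\eta)$ be a smooth convex function on $U$ with $|\nabla\Psi|\le R$. Let $Q(\tau,z)$ be a real $C^2$ function on $[-1,1]\times\R^n$ whose gradient and Hessian are bounded by $R$. Suppose that $0<\delta\le\delta_0$ and that $|Q(\tau,\nabla_\eta\Psi)|\le\delta$ in $U$ outside a set of measure at most $\delta$. Then
\[
|(\partial_\tau Q)(\tau,\nabla_\eta\Psi)|\le C\delta^{c_n}
\]
in $U'$ outside a set of measure at most $C\delta^{c_n}$.
\end{Lem}
\begin{proof}
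Write $\delta=h^{2n+2}$, $h_1=h^{3/2}$ and $\Lambda=h^{-1/6}$, so that $\delta^{c_n}=1/\Lambda$. Let $Z$ be the exceptional set. For $p=(\tau,\eta)$ put $z(p)=\nabla_\eta\Psi(p)$ and $p_1=(\tau+h_1,\eta)$. We claim that all $p\in U'$ outside a set of measure $C/\Lambda$ have the following properties:
\begin{enumerate}
\item[(a)] $p\notin Z$ and $p_1\notin Z$;
\item[(b)] the slice $\{\eta':(\tau,\eta')\in Z\}$ has measure at most $h^{2n+1}$;
\item[(c)] $\partial_\tau\Psi(p_1)-\partial_\tau\Psi(p)\le\Lambda h_1$;
\item[(d)] $|\nabla\Psi(p')-\nabla\Psi(p)|\le\Lambda h$ whenever $|p'-p|\le(R+1)h$.
\end{enumerate}
Property (a) excludes measure $2\delta$, and (b) excludes measure $Ch$ by Fubini's theorem. The pure second derivatives of $\Psi$ are nonnegative, and their integrals over $U$ are at most $C$. So the left side of (c) is nonnegative with integral at most $Ch_1$, and Chebyshev's inequality applies.

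For (d), put $a=2\sqrt{n+1}(R+1)h$ and
\[
S(p)=\sum_{i=0}^n\bigl(\Psi(p+ae_i)+\Psi(p-ae_i)-2\Psi(p)\bigr).
\]
Then $S\ge0$ and $\int_{U'}S\le Ch^2$, so $S(p)\le\Lambda h^2$ outside a set of measure $C/\Lambda$. Subtract from $\Psi$ its tangent plane at $p$. The resulting convex function lies between $0$ and $S(p)$ on the convex hull of the points $p\pm ae_i$. This hull contains the ball of radius $2(R+1)h$ about $p$. On the ball of half that radius the gradient is therefore at most $S(p)/h$. This proves the claim.

Fix such a point $p$, and let $q=\partial_\tau Q$ and $b=\nabla_zQ$, both evaluated at $(\tau,z(p))$. Replacing $Q$ by $-Q$ if necessary, we may assume $q\le0$. By (b), if $h$ is small there is a point $p_2=(\tau,\eta')\notin Z$ with $|\eta'-\eta-hb|\le h^2$. Taylor's formula, (a) and (d) give
\[
h_1q+b\cdot(z(p_1)-z(p))=O(\Lambda^2h^2),\qquad b\cdot(z(p_2)-z(p))=O(\Lambda^2h^2).
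\]
Subtracting, and using (d) again, we obtain
\begin{equation}\label{cyc}
(\eta'-\eta)\cdot(z(p_1)-z(p_2))=hh_1|q|+O(\Lambda^2h^3).
\end{equation}
On the other hand, adding three tangent plane inequalities for $\Psi$ gives
\[
\nabla\Psi(p)\cdot(p_1-p)+\nabla\Psi(p_1)\cdot(p_2-p_1)+\nabla\Psi(p_2)\cdot(p-p_2)\le0.
\]
This says that the left side of \eqref{cyc} is at most $h_1(\partial_\tau\Psi(p_1)-\partial_\tau\Psi(p))$, which is at most $\Lambda h^3$ by (c). Hence $|q|\le C\Lambda^2h^{1/2}=C/\Lambda$.
\end{proof}

We can now prove the propagation estimate. We put
\begin{equation}\label{gamma}
\beta=\frac1{100},\qquad\gamma=\frac{c_n^{d^2}}{5d^2}.
\end{equation}

\begin{Prop}\label{MainProp}
There is $\eps_0>0$ such that the following holds. If $(N,\eps)$ is admissible, $\eps\le\eps_0$ and $0\le s_0\le T/2$, then
\[
\LL(\lambda,s_0)\le e^{-N}\quad\Longrightarrow\quad\LL(\beta\lambda,s_0+\eps^{1-\gamma})\le e^{-\beta N}.
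\]
\end{Prop}
\begin{proof}
Put $\ell=\eps^{1-\gamma}\le\sqrt\eps$ and $\rho=(s-s_0)/\ell$. Constants may depend on $u$, $T$, $C_0$ and the $A_j$, but not on $N$, $\eps$ or $s_0$. Small $\eps$ forces $N$ to be large, and fixed powers of $\lambda$ are $e^{o(N)}$. We assume that the hypothesis holds and the conclusion fails. Then
\[
\|1_{|D|\le\beta\lambda}u\|_{L^2(0<\rho<1)}\ge\tfrac12e^{-\beta N}.
\]

\emph{Step 1: Localization in $y$.} We have $u=(\lambda/\pi)^{n/2}\int e^{-\lambda|y-y_0|^2}u\,dy_0$. By \eqref{solution}, the points with $|y_0|>2$ contribute $O(e^{-c\lambda})$ in $L^2H^{-\mu}$. Hence there is $y_0$ with $|y_0|\le2$ such that $w=e^{-\lambda|y-y_0|^2}u$ satisfies
\begin{equation}\label{wlower}
\|1_{|D|\le\beta\lambda}w\|_{L^2(0<\rho<1)}\ge e^{-\beta N-o(N)}.
\end{equation}
The Fourier transform of the Gaussian has modulus $(\pi/\lambda)^{n/2}e^{-|\zeta|^2/(4\lambda)}$. So the frequencies of $u$ above $\lambda$ contribute $O(e^{-c\lambda})$ to the frequencies of $w$ below $\lambda/2$. Thus
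\begin{equation}\label{wsmall}
\|1_{|D|\le\lambda/2}w\|_{L^2(\rho<0)}\le2e^{-N}.
\end{equation}
Completing the square, we also get
\begin{equation}\label{wexp}
\|e^{\nu\cdot(y-y_0)}w\|_{L^2H^{-\mu}}\le e^{|\nu|^2/(4\lambda)+o(N)},\qquad\nu\in\R^n.
\end{equation}

\emph{Step 2: A family of weights.} Fix $\chi\in C_c^\infty(-1,10)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,9]$. For $p=(\tau,\eta)$ in $U=(\beta,2\beta)\times\{|\eta|<\beta\}$ put
\[
\tilde v=e^{-N\tau\rho}E_\eta(D/\lambda)w,\qquad v=v_p=\chi(\rho)\tilde v.
\]
Since $E_\eta(\xi)\ge e^{-2\beta^2N}$ for $|\xi|\le\beta$, estimate \eqref{wlower} gives
\begin{equation}\label{vlower}
\|v\|\ge e^{-4\beta N}.
\end{equation}
By \eqref{wexp} with $\nu=0$,
\[
\bigl\|(1+|D|/\lambda)1_{|D|\ge\lambda/2}\tilde v\bigr\|_{L^2(\rho>-1)}\le(4/5)^Ne^{3\beta N+o(N)},\qquad
\|\tilde v\|_{L^2(\rho>9)}\le e^{-8\beta N+o(N)}.
\]
By \eqref{wsmall}, the norm of $1_{|D|\le\lambda/2}\tilde v$ on $\{-1<\rho<0\}$ is at most $2e^{3\beta N-N}$. These three bounds are at most $e^{-7\beta N}$. As $\eps\ge1/N$, we conclude from \eqref{vlower} that
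\begin{equation}\label{errors}
\bigl\|(1+|D|/\lambda)1_{|D|\ge\lambda/2}v\bigr\|+\|\chi'(\rho)\tilde v\|\le\eps\|v\|.
\end{equation}

Next we show that $v$ is concentrated near $y_0$. For $|\im\xi|\le1/2$ we have $|1+\xi\cdot\xi|\ge\frac34+|\re\xi|^2$ and $|\kappa(\xi)|\le1$. So $E_\eta$ is holomorphic there and $|E_\eta(\xi)|\le e^N(1+|\re\xi|^2)^{-N}$. Let $|\nu|=\lambda\sqrt\eps=N/\sqrt\eps$. The identity
\[
e^{\nu\cdot y}E_\eta(D/\lambda)w=E_\eta\bigl((D+i\nu)/\lambda\bigr)e^{\nu\cdot y}w
\]
and \eqref{wexp} give $\|e^{\nu\cdot(y-y_0)}v\|\le e^{2N}$. We take $\nu$ along the positive and negative coordinate axes, and use that $t\le3\sqrt\eps\,(1+e^{-3N}e^{|\nu|t})$ for $t\ge0$. Together with \eqref{vlower} this yields
\begin{equation}\label{yconc}
\bigl\||y-y_0|v\bigr\|\le C\sqrt\eps\,\|v\|.
\end{equation}

\emph{Step 3: Freezing the coefficients.} The function $w$ solves
\[
\partial_sw=\sum_{j=1}^nA_j\bigl(\partial_{y_j}+2\lambda(y-y_0)_j\bigr)w+A_0w.
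\]
We apply $\lambda^{-1}\chi(\rho)e^{-N\tau\rho}E_\eta(D/\lambda)$ and use Lemma \ref{conjugation}. The commutator of $E_\eta(D/\lambda)$ with $y_j$ is a Fourier multiplier whose symbol is at most $2\eps E_\eta(\cdot/\lambda)$ in modulus. Also $N/(\lambda\ell)=\eps^\gamma$. Hence \eqref{errors} and \eqref{yconc} give
\[
\Bigl\|\lambda^{-1}\partial_sv+\eps^\gamma\tau v-i\sum_{j=1}^n(A_j+R_j)\lambda^{-1}D_jv\Bigr\|\le C\sqrt\eps\,\|v\|.
\]
Put $\bA(\xi)=i\sum_{j=1}^nA_j(s_0,y_0)\xi_j$. On the support of $v$ we have $|A_j(s,y)-A_j(s_0,y_0)|\le C(\ell+|y-y_0|)$. It follows that, for $\xi$ in any fixed bounded subset of $\R^n$,
\begin{equation}\label{frozeneq}
\bigl\|\bigl(\lambda^{-1}\partial_s+\eps^\gamma\tau-\bA(\xi)\bigr)v\bigr\|\le C\sqrt\eps\,\|v\|+C\|(D/\lambda-\xi)v\|.
\end{equation}

\emph{Step 4: Concentration in frequency.} Define $\Psi(p)=N^{-1}\log\|v_p\|$ on $U$. By Plancherel's theorem,
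\[
\|v_p\|^2=\int e^{2Np\cdot X}\,d\pi,\qquad X(s,\zeta)=\bigl(-\rho,\kappa(\zeta/\lambda)\bigr),
\]
where $\pi$ is a finite positive measure, independent of $p$ and supported in $\{-1\le\rho\le10\}$. Consider the probability measure $\|v_p\|^{-2}e^{2Np\cdot X}d\pi$. With respect to it, $\nabla\Psi(p)$ is the mean of $X$, and the Hessian of $\Psi$ is $2N$ times the covariance matrix of $X$. In particular $\Psi$ is smooth and convex, $|\nabla\Psi|\le11$, and
\[
\bigl\|\bigl(\kappa(D/\lambda)-\nabla_\eta\Psi\bigr)v\bigr\|^2=\frac{\Delta_\eta\Psi}{2N}\|v\|^2.
\]
Since $\int_U\Delta_\eta\Psi\le C$, we have $\Delta_\eta\Psi\le\eps^{-1/2}$ outside a set $Z\subseteq U$ of measure at most $C\sqrt\eps$.

The map $\kappa$ is a diffeomorphism of the open unit ball onto its image. So we can fix $K\in C_c^\infty(\R^n;\R^n)$ with $K(\kappa(\xi))=\xi$ for $|\xi|\le1/2$. Put $\xi_p=K(\nabla_\eta\Psi(p))$. Using the Lipschitz continuity of $K$, \eqref{errors} and $1/N\le\eps$, we get
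\begin{equation}\label{xiconc}
\|(D/\lambda-\xi_p)v\|\le C\eps^{1/4}\|v\|,\qquad p\in U\setminus Z.
\end{equation}

\emph{Step 5: Conclusion.} Let $p\in U\setminus Z$. We insert \eqref{xiconc} in \eqref{frozeneq} and take the Fourier transform in $s$. Since $v\ne0$, there are $t\in\R$ and a unit vector $e\in\C^d$ with
\[
\bigl|\bigl(it+\eps^\gamma\tau-\bA(\xi_p)\bigr)e\bigr|\le C\eps^{1/4}.
\]
Combining this with its complex conjugate eliminates $t$:
\[
\bigl|\bigl(2\eps^\gamma\tau-\bA(\xi_p)\otimes I-I\otimes\overline{\bA(\xi_p)}\bigr)(e\otimes\bar e)\bigr|\le C\eps^{1/4}.
\]
We define
\[
Q(\tau,z)=\det\bigl(2\eps^\gamma\tau-\bA(K(z))\otimes I-I\otimes\overline{\bA(K(z))}\bigr).
\]
This function is real, because complex conjugation amounts to exchanging the tensor factors. Its derivatives of each fixed order are uniformly bounded for $|\tau|\le1$. We have shown that $|Q(\tau,\nabla_\eta\Psi)|\le C\eps^{1/4}$ in $U\setminus Z$.

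Now apply Lemma \ref{convex} successively to $Q,\partial_\tau Q,\dots,\partial_\tau^{d^2-1}Q$, on a fixed chain of nonempty convex open sets $U\Supset U_1\Supset\dots\Supset U_{d^2}$. For small $\eps$ the last exceptional set does not cover $U_{d^2}$. Therefore
\[
(d^2)!\,(2\eps^\gamma)^{d^2}=\partial_\tau^{d^2}Q\le C\eps^{c_n^{d^2}/4}.
\]
Since $\gamma d^2=c_n^{d^2}/5$, this is impossible for small $\eps$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Proof}
\subsection{Uniqueness}
Let $d$ be $d_0$ times the number of multi-indices in $1+n$ variables of length less than $r$, and define $\gamma$ by \eqref{gamma}. Replacing $M_k$ by $\max(M_k,B_k^{1+\gamma})$ preserves \eqref{root} and the inequality $\iota(\bM)\le1+\gamma$. So we may assume that $\E^{\{\bM\}}$ contains cutoff functions.

We begin with the usual reductions. Let $u$, $\varphi$ and $x_0$ be as in the definition of the uniqueness property, and suppose that $x_0\in\supp u$. Let $\nu$ be the unit vector in the direction of $\nabla\varphi(x_0)$. For small $t>0$ let $x_t$ be a point of $\supp u$ nearest to $x_0-t\nu$. Then $|x_t-x_0+t\nu|\le t$ and $(x_t-x_0)\cdot\nu\ge-o(t)$. Hence $(x_t-x_0+t\nu)/t\to\nu$. For small $t$ we have thus found an open ball which is disjoint from $\supp u$, touches it at $x_t$, and has non-characteristic boundary there.

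After a rigid motion and a quadratic change of coordinates at $x_t$, we may assume that
\[
0\in\supp u\subseteq\{s\ge|y|^2\}
\]
near the origin, and that the coefficient of $\partial_s^r$ is invertible. We multiply $P$ by its inverse. By Lemma \ref{stability}(1) the coefficients remain in $\E^{\{\bM\}}$.

The vector of all derivatives of $u$ of order less than $r$ satisfies a $d\times d$ system \eqref{system} with coefficients in $\E^{\{\bM\}}$. Indeed, the $s$-derivative of $\partial_s^{r-1}u$ is given by the equation. The $s$-derivative of any other component is a component, or a first $y$-derivative of one. We denote this vector again by $u$. If $T$ is small, we can extend it by zero to $(-2T,2T)\times\R^n$ and cut off the coefficients in $y$ without changing the equation. Locally in $s$ we have $u\in H^{-j}_sH^{-j}_y$ for some $j$. Each use of \eqref{system} gains one derivative in $s$ at the cost of one in $y$. Hence \eqref{solution} holds.

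Now choose $\sigma$ with $1+\gamma<\sigma<1/(1-\gamma)$. Let $\mathcal N$ and $C_0$ be given by Lemma \ref{frozen} for the matrices $A_j$. Take a large $N_*\in\mathcal N$ and put $\eps=(\log N_*)^{-\sigma}$. Let $N_0>N_1>\dots>N_J$ be the powers of $100$ in the interval $[\sqrt{N_*},N_*/4]$. Then $J\ge c\log N_*$, and all pairs $(N_j,\eps)$ are admissible. Since $\LL(\lambda,0)=0$ for all $\lambda$, Proposition \ref{MainProp} gives by induction
\[
\LL\bigl(N_j/\eps,\ \min(j\eps^{1-\gamma},T/2)\bigr)\le e^{-N_j},\qquad0\le j\le J.
\]
By the choice of $\sigma$,
\[
J\eps^{1-\gamma}\ge c(\log N_*)^{1-\sigma(1-\gamma)}\longrightarrow\infty.
\]
Hence $\LL(\sqrt{N_*},T/2)\le e^{-\sqrt{N_*}}$ for all large $N_*\in\mathcal N$. So $u=0$ for $s<T/2$, which contradicts $0\in\supp u$. This proves Theorem \ref{Main}(1).

\subsection{Non-uniqueness}
Put $p=r-1$, $q=p+5$ and $\varpi=e^{i\pi/6}$, so that $\sigma=q/p$. Writing $D_j=D_{y_j}$, we shall perturb the operator
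\[
P_0=(\partial_s-D_4)^r-(-\varpi)^rD_1^{r-1}\bigl(D_3+\varpi(sD_1-D_2)\bigr)
\]
by terms of order at most one.

Let $s_0>0$ be small, and define
\[
\ell_k=s_k^{p+2},\qquad s_{k+1}=s_k-\ell_k,\qquad G(s)=\exp(s^{-p}),\qquad G_k=G(s_k).
\]
Then $s_k$ decreases to $0$, and $\sum_ke^{-G_k}\le\sum_k\ell_k\le1$. For $(z,y)\in\C^{1+5}$ we write $s=\re z$, $G=G(s)$ and $X_k=(s-s_k)/\ell_k$. We work in the cusps
\[
\Omega_2=\{0<s<s_0,\ |\im(z,y)|<2s^q\},\qquad\Omega_1=\{0<s<s_0/2,\ |\im(z,y)|<s^q\}.
\]
Below, $o(1)$ refers to $s_0\to0$, uniformly in $k$ and in $\Omega_2$, and constants depend only on $r$. At each point only boundedly many $k$ satisfy $|X_k|\le3$, and for these $G_k=(1+o(1))G$.

\medskip
\emph{Step 1: Solutions of $P_0U=0$.} Consider the entire function
\[
W(z)=\int\exp\Bigl(\frac{t^{r+1}}{r+1}-zt\Bigr)dt,
\]
where the contour runs from $\infty e^{-i\pi/(r+1)}$ to $\infty e^{i\pi/(r+1)}$. Integration by parts gives $W^{(r)}=(-1)^rzW$. With $\nu=1/(r+1)$, Hankel's formula shows that $W(z)$ is a nonzero multiple of the Wright function
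\[
\sum_{j\ge0}\frac{(-\nu^{-\nu}z)^j}{j!\,\Gamma(1-\nu-\nu j)}.
\]
For $r=2$ it is a multiple of the Airy function. Since $\nu\le1/3$, Wright's asymptotic expansion \cite{Wright} is valid in every sector $|\arg z|\le\pi-c$ with $c>0$. It gives there
\begin{equation}\label{wright}
\log|W(z)|=-\frac r{r+1}\re z^{1+1/r}+O(\log|z|),\qquad|z|\to\infty.
\end{equation}

We set
\[
\lambda_k=4rG_ks_k^{-p-4},\qquad\varrho_k(z)=s_k^r+\varpi(z-s_k),\qquad w_k(z)=W\bigl(\lambda_k^{r/(r+1)}\varrho_k(z)\bigr),
\]
\[
\xi_k=\bigl(\lambda_k,\ \lambda_ks_k,\ \lambda_ks_k^r,\ \lambda_ks_k\re\varpi,\ (-1)^k\bigr),
\]
\[
U_k(z,y)=\exp\bigl(-G_k+i\xi_k\cdot y+\xi_{k,4}(z-s_k)\bigr)\frac{w_k(z)}{w_k(s_k)}.
\]
Since $w_k^{(r)}=(-\varpi)^r\lambda_k^r\varrho_kw_k$, we have $P_0U_k=0$. We claim that in $\Omega_2$
\begin{align}
\bigl|\log|U_k|\bigr|&\le C_1G_k(1+X_k^2),\label{Uglobal}\\
\log|U_k|&=-\bigl(1+X_k^2+o(1)\bigr)G\qquad\text{if }|X_k|\le3.\label{Ulocal}
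\end{align}

The distance from $\varrho_k(s)$ to $(-\infty,0]$ is at least $c(s_k^r+|s-s_k|)$, while $|\im z|=o(1)(s_k^r+|s-s_k|)$. So \eqref{wright} applies. With $h_k=\frac r{r+1}\varrho_k^{1+1/r}$ we have $|h_k'|\le1$ and $h_k'(s_k)=\varpi s_k$. Hence
\[
\log|U_k|=-G_k-\lambda_k\re\bigl(h_k(s)-h_k(s_k)-h_k'(s_k)(s-s_k)\bigr)+O(\log\lambda_k+\lambda_ks^q).
\]
On the real axis $h_k''=r^{-1}\varpi^2\varrho_k^{1/r-1}=O(s_k^{-p})$. If $|X_k|\le3$, then $\re h_k''=(1+o(1))s_k^{-p}/(2r)$. Moreover $\lambda_ks_k^{-p}\ell_k^2=4rG_k$. Finally, $\lambda_ks^q\le Cs_kG_k$ if $s\le2s_k$, and $\lambda_ks^q\le CG_kX_k^2$ otherwise. This proves \eqref{Uglobal} and \eqref{Ulocal}.

\medskip
\emph{Step 2: Holomorphic cutoffs.} Let $\Phi(Z)=\pi^{-1/2}\int_{-\infty}^Ze^{-t^2}dt$. Then $|\Phi(Z)|\le e^{-\re Z^2}$ for $\re Z\le0$, and $|1-\Phi(Z)|\le e^{-\re Z^2}$ for $\re Z\ge0$. For $a>0$ put
\[
S_a(z)=\Phi(Z),\qquad Z=\bigl(H(z)+H(a)\bigr)(z-a),\qquad H(z)=z^{-p-3}\exp(z^{-p}/2).
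\]
In $\Omega_2$ we have $H(z)=H(s)(1+O(s^4))$. Let $a=s_k+b\ell_k$ with $|b|\le2$.

If $|X_k|\le3$, then $|\im Z|\le Cs^2G^{1/2}$, and so $|S_a|\le e^{o(1)G}$.

If $|X_k-b|\ge1/10$, then $|s-a|\ge c\ell_k(1+|X_k|)$ and $|s-a|\ge cs^{p+2}$. In this case $Z=(H(s)+H(a))(s-a)(1+o(1))$, and therefore
\[
\re Z^2\ge c\bigl(s^{-2}G+s_k^{-2}G_k(1+X_k^2)\bigr).
\]
For small $s_0$ it follows that
\[
|S_a-1_{s>a}|\le\tfrac12\delta_k,\qquad\text{where }\delta_k=\exp\bigl(-3G-(C_1+1)G_k(1+X_k^2)\bigr).
\]
By \eqref{Uglobal},
\begin{equation}\label{tails}
\sum_k\delta_k\max\bigl(|U_k|,|U_k|^{-1}\bigr)\le e^{-3G}.
\end{equation}

With $a_k=(s_k+s_{k+1})/2$ we define
\[
\chi_k=S_{s_k-3\ell_k/2}-S_{s_k+3\ell_k/2},\qquad\zeta_0=S_{a_0},\qquad\zeta_k=S_{a_k}-S_{a_{k-1}}\quad(k\ge1).
\]
Then $\sum_k\zeta_k=1$ in $\Omega_2$, and the estimates above give
\begin{equation}\label{cutoffs}
\begin{aligned}
|\chi_k|+|\zeta_k|&\le e^{o(1)G}&&\text{if }|X_k|\le3,&\qquad|\chi_k-1|&\le\delta_k&&\text{if }|X_k|\le4/3,\\
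|\chi_k|&\le\delta_k&&\text{if }|X_k|\ge2,&|\zeta_k|&\le\delta_k&&\text{if }|X_k|\ge2/3.
\end{aligned}
\end{equation}

\medskip
\emph{Step 3: The solution.} Put $u=\sum_k\chi_kU_k$. By \eqref{Uglobal}--\eqref{cutoffs}, the series converges locally uniformly in $\Omega_2$, we have $|u|\le e^{-(1-o(1))G}$, and
\begin{equation}\label{remainder}
\sum_{|X_k|\ge1}|\chi_kU_k|+\sum_{|X_k|\le4/3}|(\chi_k-1)U_k|\le e^{-(2-o(1))G}.
\end{equation}
Given a point of $\Omega_1$, subtract from $u$ those $U_k$ for which $|X_k|\le7/6$ at this point. This does not change $f=P_0u$. By \eqref{remainder}, the difference is at most $e^{-(2-o(1))G}$ on a polydisc of radius $cs^q$ about the point. Cauchy's inequalities give
\begin{equation}\label{f}
|f|\le e^{-(2-o(1))G}\qquad\text{in }\Omega_1.
\end{equation}

\medskip
\emph{Step 4: The operator.} The variable $y_5$ separates even from odd indices. We put
\[
u_\pm=\tfrac12(1\pm D_5)u=\sum_{(-1)^k=\pm1}\chi_kU_k,\qquad b_\pm=\sum_{(-1)^k=\pm1}\frac{\zeta_k}{U_k},\qquad F=b_+u_++b_-u_-.
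\]
By \eqref{Uglobal}--\eqref{cutoffs}, the $b_\pm$ are holomorphic in $\Omega_2$ and
\begin{equation}\label{b}
|b_\pm|\le e^{(13/9+o(1))G}.
\end{equation}
We have $F-1=\sum_k\zeta_k(u_\pm-U_k)/U_k$, where the sign in the $k$-th term is $(-1)^k$. The terms with $|X_k|\ge2/3$ add up to at most $2e^{-3G}$ by \eqref{tails}. If $|X_k|\le2/3$, then $|X_j|\ge1$ whenever $|j-k|\ge2$. So \eqref{remainder} bounds $u_\pm-U_k$, and the term is at most $e^{-(5/9-o(1))G}$. Thus $|F-1|\le1/2$, and we can define
\[
P=P_0-\frac f{2F}\bigl(b_+(1+D_5)+b_-(1-D_5)\bigr).
\]
Then $Pu=0$ in $\Omega_1$.

We now fix $s_0$ small enough. By \eqref{f} and \eqref{b}, the coefficients of $P-P_0$ are holomorphic in $\Omega_1$ and bounded by $e^{-G/2}$. The same is true of $u$. If $g$ is any of these functions, then Cauchy's inequalities give, at real points with $0<s<s_0/4$,
\[
|\partial^\alpha g|\le C^{k}k!\,t^{\sigma k}\exp(-e^t/2),\qquad k=|\alpha|,\quad t=s^{-p}.
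\]
The right side tends to $0$ as $s\to0$. Moreover, $t^{\sigma k}\exp(-e^t/2)\le1$ when $t\ge C\log(k+e)$. Hence $|\partial^\alpha g|\le C^{k+1}B^\sigma_k$, and $g$, extended by zero for $s\le0$, belongs to $\E^{\{\bB^\sigma\}}$.

Since $r\ge2$, the operators $P$ and $P_0$ have the same principal part, so $\{s=0\}$ is non-characteristic. Since $F\ne0$, the functions $u$ and $D_5u$ have no common zero with $s>0$. Hence $\supp u=\{s\ge0\}$ near the origin. This proves Theorem \ref{Main}(2).

\section{Remarks}\label{Remarks}
\subsection{Unique continuation for elliptic systems}
For a weakly regular sequence $\bM$, it is shown in \cite{F22} that solutions of elliptic equations $Pu=0$ with coefficients in $\E^{[\bM]}$ belong to $\E^{[\bM]}$. This gives unique continuation when the class is quasianalytic. Theorem \ref{MainSeq} gives it also for classes such as \eqref{nqa}, where regularity alone says nothing about supports.

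\begin{Cor}
Let $\bM$ be a weight sequence with $\iota(\bM)\le1$. Let $P$ be a square elliptic system with coefficients in $\E^{\{\bM\}}(\Omega)$, where $\Omega$ is connected. If $Pu=0$ and $u$ vanishes on a nonempty open set, then $u=0$.
\end{Cor}
\begin{proof}
Otherwise there is an open ball in $\Omega\setminus\supp u$ whose boundary meets $\supp u$ at a point of $\Omega$. This boundary is non-characteristic, which contradicts Theorem \ref{MainSeq}.
\end{proof}

\subsection{Final Remarks}
Theorem \ref{MainSeq} is exact for operators of all orders taken together. For a fixed order we do not determine the threshold. Let $\sigma_r$ be the supremum of those $\sigma$ for which all scalar operators of order $r\ge2$ in six variables with coefficients in $\E^{\{\bB^\sigma\}}$ have the uniqueness property. Theorem \ref{Main} shows that
\[
1<\sigma_r\le1+\frac5{r-1}.
\]
In particular, the order of the counterexamples in six variables has to tend to infinity as $\sigma\to1$. The lower bound which comes from \eqref{gamma} is far from the upper bound, and the exact value of $\sigma_r$ remains open.

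\end{document}
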